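\documentclass[12pt]{article}
\usepackage{amsmath, amsthm, amssymb, mathrsfs}

\newtheorem*{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}


\begin{document}

\title{Boundary rigidity problem for surfaces with the boundary at infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $(M,g)$ be a complete simply connected surface of bounded geometry
with a uniformly hyperbolic geodesic flow. Its curvature may change
sign, and no group is assumed to act on it. The geodesics of $M$ are
labelled by pairs of points of the circle at infinity $\Gamma$ and
carry the Liouville measure $\lambda$, which encodes the renormalized
distances between the points of $\Gamma$. We prove that
$(\Gamma,\lambda)$ determines $(M,g)$ up to isometry. As a
consequence, simple asymptotically hyperbolic surfaces are boundary
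rigid, and the marked length spectrum rigidity of Anosov surfaces
extends to the noncompact case.

The proof is algebraic. The measure $\lambda$ determines a Banach
algebra of functions on the manifold of geodesics, which consists of
the first integrals that are holomorphic in the angular variable. The
points of $M$ are recovered as the zero sets of certain elements of
this algebra.
\end{abstract}

\noindent{\bf Key words:}\,\,\,boundary rigidity, asymptotically
hyperbolic surfaces, Liouville measure, algebras of holomorphic
functions.

\bigskip

\subsubsection*{About the paper}

\noindent$\bullet$\,\,\,A compact simple surface is determined by the
distances between its boundary points (Pestov and Uhlmann \cite{PU}).
Graham, Guillarmou, Stefanov and Uhlmann \cite{GGSU} posed the same
problem for asymptotically hyperbolic manifolds. There the boundary
lies at infinity and the distances have to be renormalized. In
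dimension two this is the question whether entanglement entropies
determine the bulk geometry \cite{RT}. The answer is known to be
positive for negatively curved surfaces (Lefeuvre \cite{Lef}) and
within a fixed conformal class (Humbert and Mu\~noz-Thon \cite{HM}).
To our knowledge, the case of general simple surfaces has remained
open. We settle it as a corollary of a theorem that assumes no
asymptotics of the metric at all.
\smallskip

\noindent$\bullet$\,\,\,Two methods are available in problems of this
kind. The method of Otal \cite{Otal} and Croke \cite{Croke} needs a
sign of the curvature. Under this restriction, rigidity is also known
for surfaces with cusps \cite{Cao}, and Biswas \cite{Bis} proved that a
plane of pinched negative curvature is determined by its cross-ratio at
infinity. This is the statement closest to ours. The second method
allows any sign of the curvature. It first finds the conformal class
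and then compares areas. It gives the theorem of \cite{PU} and the
marked length spectrum rigidity of closed Anosov surfaces (Guillarmou,
Lefeuvre and Paternain \cite{GLP}), and through the latter the marked
boundary rigidity of compact surfaces \cite{EL}. In our setting the
curvature has no sign and the area is infinite, so neither method
applies. We recover the points of the surface one by one instead.
\smallskip

\noindent$\bullet$\,\,\,The idea of using an algebra determined by the
data comes from the work of Badanin,
Belishev and Korikov \cite{BBK} on impedance tomography, which develops
\cite{Bel}. They show that the data determine an algebra of holomorphic
functions on an auxiliary manifold. An element is recognized by the
fact that its square again satisfies the linear relations given by the
data. Functions that are real on a boundary are continued to the
double, and a copy of the surface is assembled from the algebra. These
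three steps have analogues in Proposition~\ref{P2}, Lemma~\ref{L7} and the
last section below.

We also use the commutator formula and the normal operator of
\cite{PU}, and the Pestov identity. For functions on simple
asymptotically hyperbolic manifolds, estimates like those of
Proposition~\ref{P1} are due to Eptaminitakis \cite{Ept}. Products of
fibrewise holomorphic first integrals appear in \cite{PSU}. The view of
the points of a surface as holomorphic discs is taken from twistor
theory \cite{LM,BP}.

\subsubsection*{Statement of problem and results}

\noindent$\bullet$\,\,\,We call a smooth complete simply connected
surface $(M,g)$ an {\it Anosov plane} if
\begin{itemize}
\item[(A1)] the Gauss curvature $K$ and each of its covariant
derivatives are bounded;
\item[(A2)] there are $c,\kappa>0$ such that, along every unit speed
geodesic, the Jacobi equation $j''+Kj=0$ has a positive solution $j^+$
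on $\mathbb R$ with $j^+(t)\ge c\,e^{\kappa(t-s)}j^+(s)$ for all
$s\le t$.
\end{itemize}
Condition (A2) says that there are no conjugate points and that the
geodesic flow is uniformly hyperbolic. The universal cover of a closed
Anosov surface is an example.

As we recall below, $M$ is compactified by a circle $\Gamma$, and the
manifold $G$ of oriented geodesics is identified with
$\{(\xi,\eta)\in\Gamma\times\Gamma\,|\,\xi\ne\eta\}$ by
$\xi=\gamma(-\infty)$, $\eta=\gamma(+\infty)$. For a function $f$ on
the unit tangent bundle $SM$, put
$If(\gamma):=\int_{\mathbb R}f(\gamma(t),\dot\gamma(t))\,dt$. The {\it
Liouville measure} $\lambda$ on $G$ is defined by
\begin{equation}\label{santalo}
\int_{SM}f\,dA\,d\theta=\int_G If\,d\lambda ,
\end{equation}
where $dA$ is the area and $\theta$ is the angle in the fibre. To know
$\lambda$ is the same as to know the cross-ratio on $\Gamma$: see
(\ref{cross}). The problem is to determine $(M,g)$ from
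$(\Gamma,\lambda)$.

\begin{Theorem}
Let $M_1,M_2$ be Anosov planes, and let $\Phi:\Gamma_1\to\Gamma_2$ be a
homeomorphism such that $\Phi\times\Phi$ carries $\lambda_1$ to
$\lambda_2$. Then $\Phi$ is the boundary map of an isometry
$M_1\to M_2$.
\end{Theorem}

\noindent$\bullet$\,\,\,Let $\overline S$ be a compact connected
surface with boundary, $S$ its interior, and $\rho$ a boundary defining
function. A metric $g$ on $S$ is {\it asymptotically hyperbolic} if
$\rho^2g$ extends to a smooth metric on $\overline S$ with
$|d\rho|_{\rho^2g}=1$ on $\partial\overline S$. We call it {\it
admissible} if it has no conjugate points and no complete geodesic
carries a nonzero bounded normal Jacobi field. The simple metrics of
\cite{GGSU} are admissible, and so are the negatively curved ones.
Trapped geodesics are allowed.

Let $\xi\ne\eta$ be boundary points of the universal cover of
$\overline S$, and let $\gamma$ be the geodesic that joins them. The
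{\it marked renormalized boundary distance} is
$$
d^R_g(\xi,\eta):=\lim_{\varepsilon\to0}
\big[\,{\rm length}(\gamma\cap\{\rho\ge\varepsilon\})
+2\log\varepsilon\,\big].
$$
For a simple metric, $\overline S$ is a disc and there is no marking.

\begin{cor}\label{C1}
Let $g_1,g_2$ be admissible metrics on $S$ with $d^R_{g_1}=d^R_{g_2}$,
each taken with some defining function. Then $g_1=\psi^*g_2$ for a
diffeomorphism $\psi$ of $\overline S$ that is the identity on
$\partial\overline S$.
\end{cor}

\begin{cor}\label{C2}
Let $g_1,g_2$ be bi-Lipschitz equivalent metrics on a connected surface
$S$, whose universal covers are Anosov planes. Suppose that the limit
set of $\pi_1(S)$ is the whole of $\Gamma$. If the infimum of the
lengths of loops in each free homotopy class is the same for $g_1$ and
$g_2$, then the metrics are isometric.
\end{cor}

For closed $S$, Corollary~\ref{C2} is the theorem of \cite{GLP}. Here
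$S$ may also have cusps or infinite genus.

\subsubsection*{Preliminaries}

\noindent$\bullet$\,\,\,From now on, $M$ is an oriented Anosov plane
with the distance $d$ and a base point $o$. The constants in $\lesssim$
and $\asymp$ do not depend on the points and geodesics involved.

Normalize $j^+(0)=1$. The function $U^+:=(j^+)'/j^+$ solves the Riccati
equation $U'+U^2+K=0$ on the whole line, so $|U^+|^2\le\sup|K|$. Two
more solutions of the Jacobi equation are
$$
j^-(t)=j^+(t)\int_t^\infty (j^+)^{-2},\qquad
j(t)=j^+(t)\int_0^t(j^+)^{-2}.
$$
Put $U^-:=(j^-)'/j^-$ and $D:=U^+-U^-$. Then (A2) gives
$j^-\asymp1/j^+$, $D\asymp1$, and $j\asymp j^+$ for $t\ge1/2$.

Since $j>0$ for $t>0$, the polar coordinates about any point $x$ are
global. In them $g=dr^2+J^2d\theta^2$, where $J=J(x,y)$ is symmetric in
the centre $x$ and the current point $y$. Along each ray,
\begin{equation}\label{growth}
J(r)\gtrsim e^{\kappa(r-s)}J(s)\gtrsim e^{\kappa r},
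\qquad 1/2\le s\le r .
\end{equation}
Thus the radial projection onto a smaller circle contracts lengths
exponentially. This has the following standard consequences.

The geodesics diverge exponentially, so $M$ is Gromov hyperbolic
\cite[III.H.1]{BH}. Distinct rays from $x$ are not asymptotic, so the
circle $S_xM$ is identified with the ideal boundary $\Gamma$. Let
$\nu_x$ be the image of $d\theta$ on $\Gamma$. Now apply the
contraction with the centre far out on a geodesic. It shows that two
geodesics with a common end approach each other exponentially at this
end, and that they coincide if both ends are common. This gives the
identification of $G$ used above.

As $y\to\eta\in\Gamma$, the gradient $\nabla_zd(z,y)$ converges locally
uniformly in $z$. Hence the Gromov product
$(x|y):=\frac12[d(o,x)+d(o,y)-d(x,y)]$ extends continuously to pairs of
distinct points of $M\cup\Gamma$. By (\ref{santalo}), the geodesics
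that cross a segment of length $L$ have measure $4L$ (Crofton's
formula). Apply this to the sides and diagonals of a quadrilateral and
send its vertices to infinity. As in \cite{Otal}, one gets
\begin{equation}\label{cross}
\lambda([\xi_1,\xi_2]\times[\xi_3,\xi_4])
=2\big[(\xi_1|\xi_4)+(\xi_2|\xi_3)-(\xi_1|\xi_3)-(\xi_2|\xi_4)\big]
\end{equation}
for cyclically ordered $\xi_1,\dots,\xi_4\in\Gamma$.

\begin{Lemma}\label{L1}
{\rm a)} On the set $\{d\ge1\}\subset M\times M$, each covariant
derivative of positive order of $d$ and of $\log J$ is bounded.

{\rm b)} The functions $U^\pm$ are Lipschitz on $SM$.

{\rm c)} As $y\to\eta\in\Gamma$, the ratio $J(o,y)/J(z,y)$ converges in
$C^\infty_{\rm loc}$ with respect to $z$. Its limit $k(z,\eta)$ is
positive and continuous.
\end{Lemma}

\begin{proof}
a) In the polar coordinates about $y$, put $e_1=\partial_r$,
$e_2=J^{-1}\partial_\theta$ and $u=e_1\log J$. The function $u$ is
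bounded for $r\ge1/2$. From $e_1u=-u^2-K$ and $[e_1,e_2]=-ue_2$ one
gets, for $n\ge1$,
\begin{equation}\label{ode}
\begin{split}
e_1(e_2^nu)&=-(n+2)\,u\,e_2^nu+\dots,\\
e_1(e_2^n\log J)&=-n\,u\,e_2^n\log J+e_2^nu+\dots
\end{split}
\end{equation}
The dots are polynomials in the covariant derivatives of $K$, in $u$,
and in $e_2^iu$, $e_2^i\log J$ with $1\le i<n$. The values at $r=1/2$
are bounded by (A1), and the solutions of the homogeneous equations
decay exponentially by (\ref{growth}). By induction, all these
quantities are bounded. Their $e_1$-derivatives are given by the
equations, and the connection coefficients of the frame are $0$ and
$\pm u$. This bounds the derivatives in one variable and, by symmetry,
in the other. The mixed derivatives are then bounded by interior
estimates for the elliptic operators $\Delta_x^n+\Delta_y^n$.

b) For a vector in $SM$, let $j_T$ be the solution along its geodesic
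with $j_T(-T)=0$, $j_T(0)=1$, and put $u_T:=j_T'(0)$. This is a smooth
function on $SM$. The difference of two Riccati solutions obeys
$(u-U^+)'=-(u+U^+)(u-U^+)$, so $u_T\to U^+$ uniformly and exponentially
as $T\to\infty$. Under a unit variation of the vector,
$$
\delta u_T=-\int_{-T}^0 j_T(t)^2\,\delta K(t)\,dt .
$$
Here $j_T\lesssim j^+$. Also $|\delta K|\lesssim1/j^+$, because every
Jacobi field with unit data is $O(1/j^+)$ for $t\le0$. So $\delta u_T$
is bounded uniformly in $T\ge1$, and $U^+$ is Lipschitz. Finally,
$U^-(x,v)=-U^+(x,-v)$.

c) For $n=1$, the dots in (\ref{ode}) are $-e_2K$ and $0$. Hence $e_2u$
and $e_2\log J$ approach exponentially the bounded solutions of the
same equations with $U^+$ in place of $u$. These solutions are
continuous functions on $SM$. So $\nabla_z\log J(z,y)$ differs by
$o(1)$ from a continuous function of $(z,\nabla_zd(z,y))$, and
therefore converges locally uniformly as $y\to\eta$. Part a) upgrades
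the convergence to $C^\infty_{\rm loc}$.
\end{proof}

\begin{Lemma}\label{L2}
For small $\varepsilon>0$, the kernel
$e^{\varepsilon d}J^{-1}{\bf 1}_{\{d\ge1\}}$ defines a bounded operator
in $L^2(M)$. Also, $\|h\|_{L^2}\lesssim\|\nabla h\|_{L^2}$ for
$h\in C_c^\infty(M)$.
\end{Lemma}

\begin{proof}
Take $\varepsilon<\delta<\kappa/2$ and $m:=e^{-\delta d(o,\cdot)}$. For
$y=\exp_x(r\theta)$, write $d(o,y)=d(o,x)+r-2\tau$, where $\tau\ge0$.
By hyperbolicity, if $\tau\ge t$, then the ray $\theta$ passes within a
bounded distance of the point of $[x,o]$ at the distance $t$ from $x$.
By (\ref{growth}), such $\theta$ have measure $\lesssim e^{-\kappa t}$.
Therefore
$$
\int_M \frac{e^{\varepsilon d(x,y)}}{J(x,y)}\,m(y)\,dA(y)
=m(x)\int_0^\infty\!\!\int e^{(\varepsilon-\delta)r+2\delta\tau}
\,d\theta\,dr\lesssim m(x),
$$
and the Schur test applies. The second claim is the weighted Hardy
inequality on the rays from $o$. It holds because
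$\int_0^rJ\cdot\int_r^\infty J^{-1}$ is bounded.
\end{proof}

Let $W^s$ be the $L^2$ Sobolev spaces on $M$, and
$W^\infty:=\bigcap_s W^s$. By Lemma~\ref{L2}, the Laplacian
$\Delta:W^{s+2}\to W^s$ is an isomorphism. Put
$\langle r\rangle:=(1+d(o,\cdot)^2)^{1/2}$. We say that a smooth
function or form is {\it decaying} if it and all its derivatives are
$O(1/J(o,\cdot))$ at infinity. By (\ref{growth}), it then belongs to
$e^{-\varepsilon\langle r\rangle}W^\infty$ for $2\varepsilon<\kappa$.
\smallskip

\noindent$\bullet$\,\,\,Let $X$ be the geodesic vector field on $SM$,
$V:=\partial_\theta$ and $Y:=[V,X]$. These fields preserve
$dA\,d\theta$, and $[V,Y]=-X$, $[X,Y]=KV$. Functions and 1-forms on $M$
are regarded as functions on $SM$. For instance, $Yh=-{*dh}$.

A function on $SM$ is a sum of {\it modes}, $u=\sum u_n$ with
$Vu_n=inu_n$. One has $X=\eta_++\eta_-$ and $Y=i(\eta_+-\eta_-)$, where
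$\eta_\pm$ shifts the number of the mode by $\pm1$. The equation
$\eta_-u_n=0$ means that $u_n$ is a holomorphic $n$-differential
\cite{PSUbook}. The fibrewise Hilbert transform is
$Hu:=-i\sum{\rm sgn}(n)\,u_n$. Comparing modes, one gets the formula of
Pestov and Uhlmann:
\begin{equation}\label{PU}
Xu=0\quad\Longrightarrow\quad XHu=Yu_0+(Yu)_0 .
\end{equation}
It holds in the sense of distributions for $u\in L^2_{\rm loc}$.

For a function $a$ on $G$, let $a^\sharp$ be its lift to $SM$, so that
$Xa^\sharp=0$. If $a\in L^2(G):=L^2(G,\lambda)$, then
$a^\sharp\in L^2_{\rm loc}$. The words {\it even} and {\it odd} refer
to the reversal of geodesics.

\subsubsection*{Ray transforms on $M$}

\noindent$\bullet$\,\,\,Let $I_+f$ and $I_-f$ be the functions on $SM$
obtained by integrating $f$ over the forward and the backward
half-geodesic. Let $f$ be a function or a 1-form on $M$, and
$\psi\in C_c^\infty(SM)$. Passing to polar coordinates, one has
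\begin{equation}\label{kernel}
\int_{SM}\psi\,I_+f=\iint
\frac{\psi(z,-\nabla_zd)\,f(y,\nabla_yd)}{J(z,y)}\,dA(z)\,dA(y),
\qquad d=d(z,y),
\end{equation}
and similarly for $I_-$. By Lemma~\ref{L1}, the right-hand side pairs
$f$ with a decaying function or form. So $I_\pm$ extend continuously
from every $W^s$ to the distributions on $SM$. Also, each
$a\in C_c^\infty(G)$ equals $I\psi$ for some $\psi$, so the modes
$0,\pm1$ of $a^\sharp$ are decaying.

Formula (\ref{kernel}) also gives the kernel of $I^*I$ on functions and
on 1-forms. Split it by a cutoff into a part supported in $\{d\le2\}$
and a part supported in $\{d\ge1\}$. By Lemmas~\ref{L1} and~\ref{L2},
the second part maps every $W^s$ continuously to $W^\infty$. The first
part is a pseudodifferential operator of order $-1$
\cite{PU,PSUbook}. Its principal symbol at a covector $\zeta$ is
$4\pi|\zeta|^{-1}$ on functions, and $4\pi|\zeta|^{-1}$ times the
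projection onto $\zeta^\perp$ on 1-forms. By (A1), it belongs to the
uniform calculus on a manifold of bounded geometry \cite{Shu}. Hence
$I^*I:W^s\to W^{s+1}$ and $I:W^{-1/2}\to L^2(G)$ are bounded.

Introduce two operators on scalar functions,
$$
T_0\varphi:=I\varphi,\quad \varphi\in W^{-1/2};\qquad
T_1h:=I(Yh),\quad h\in W^{1/2}.
$$
The values of $T_0$ are even and those of $T_1$ are odd. By
(\ref{santalo}),
\begin{equation}\label{adj}
T_0^*a=2\pi\,(a^\sharp)_0,\qquad T_1^*a=-2\pi\,(Ya^\sharp)_0 .
\end{equation}
The operators $N_i:=T_i^*T_i$ have the principal symbols
$4\pi|\zeta|^{2i-1}$. So the uniform calculus provides operators $Q_i$
of order $1-2i$ with
\begin{equation}\label{param}
Q_iN_i={\rm id}-R_i,\qquad
R_i:W^s\to W^\infty\ \text{ continuous for all } s .
\end{equation}
Since $M$ is not compact, $R_i$ need not be compact. The following form
of the Pestov identity replaces compactness.

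\begin{Lemma}\label{L3}
For functions $\varphi$ and 1-forms $\alpha$ of class $W^2$,
$$
\|\varphi\|_{L^2}^2\lesssim\|I\varphi\|_{L^2(G)}\|\varphi\|_{W^2},
\qquad
\|d\alpha\|_{W^{-1}}^2\lesssim\|I\alpha\|_{L^2(G)}\|\alpha\|_{W^2}.
$$
\end{Lemma}

\begin{proof}
Let $f$ stand for $\varphi$ or $\alpha$. By density, we may assume that
it is real, smooth and compactly supported. Put $a=If$, $u=I_+f$ and
$\tilde u=-I_-f$. Then $Xu=X\tilde u=-f$ and $u-\tilde u=a^\sharp$. The
commutation relations give $XVu=-Vf-Yu$ and
$$
(X^2+K)Vu=\omega:=Yf-XVf ,
$$
and the same for $\tilde u$. If $f=\varphi$, then $\omega=Y\varphi$ and
$\int\omega\,Vu=\int(X\varphi)\,u=\int\varphi^2$. If $f=\alpha$, then
$\omega=-{*d\alpha}$ is constant on the fibres and $\int\omega\,Vu=0$.
Here and below the integrals are taken over $SM$.

Since $X^2+K=(X+U^\pm)(X-U^\pm)$, the functions
$$
q^+:=(X-U^+)V\tilde u,\qquad q^-:=(X-U^-)Vu
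$$
satisfy $(X+U^\pm)q^\pm=\omega$. They vanish on the geodesics that miss
${\rm supp}\,f$. On the other geodesics, $q^+$ vanishes in the far past
and decays exponentially in the future, while $q^-$ does the opposite.
Put $b:=(q^--q^+)/D$. The relation $XD=-(U^++U^-)D$ gives
$(X-U^+)b=q^+$. Integrating by parts along the geodesics, we get
$$
\int\omega\,b=\int b\,(X+U^+)q^+=-\int (q^+)^2 .
$$
Next, $(X-U^+)Vu=q^+-(Y+U^+V)a^\sharp$, whence
$Vu=b+D^{-1}(Y+U^+V)a^\sharp$. Thus
$$
\int(q^+)^2+\int\omega\,Vu
=-\int a^\sharp\,\big[\,Y(\omega/D)+V(U^+\omega/D)\,\big].
$$
By Lemma~\ref{L1}\,b), the bracket is
$\lesssim m:=\sum_{n\le2}|\nabla^nf|$. So the right-hand side is
$\lesssim\int_G|a|\,Im\,d\lambda\lesssim\|a\|_{L^2(G)}\|f\|_{W^2}$.
This proves the first estimate. For the second, note that
$\int\omega\chi=\int q^+(U^+-X)\chi$ for $\chi\in C_c^\infty(M)$. Hence
$\|d\alpha\|_{W^{-1}}\lesssim\|q^+\|_{L^2}$.
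\end{proof}

\begin{prop}\label{P1}
One has $\|T_0\varphi\|\asymp\|\varphi\|_{W^{-1/2}}$ and
$\|T_1h\|\asymp\|h\|_{W^{1/2}}$. For small $\varepsilon>0$, the
operator
$\Delta N_0:e^{-\varepsilon\langle r\rangle}W^3\to
e^{-\varepsilon\langle r\rangle}W^2$ is an isomorphism.
\end{prop}

\begin{proof}
By (\ref{param}), $\varphi=Q_0N_0\varphi+\varphi'$ with
$\varphi'=R_0\varphi$. The first summand is $O(\|T_0\varphi\|)$ in
$W^{-1/2}$. Therefore $\|T_0\varphi'\|\lesssim\|T_0\varphi\|$. Also
$\|\varphi'\|_{W^2}\lesssim\|\varphi\|_{W^{-1/2}}$. Applying
Lemma~\ref{L3} to $\varphi'$, we obtain
$$
\|\varphi\|_{W^{-1/2}}\lesssim\|T_0\varphi\|
+\|T_0\varphi\|^{1/2}\|\varphi\|_{W^{-1/2}}^{1/2},
$$
which gives the lower bound for $T_0$. Lemmas~\ref{L2} and~\ref{L3}
give
$\|h\|_{W^1}^2\lesssim\|\Delta h\|^2_{W^{-1}}
\lesssim\|T_1h\|\,\|h\|_{W^3}$, so the same argument applies to $T_1$.

It follows that $N_0:W^s\to W^{s+1}$ is an isomorphism for $s=-1/2$
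and, by (\ref{param}), for all $s\ge-1/2$. Hence
$\Delta N_0:W^3\to W^2$ is an isomorphism. Conjugation by
$e^{\varepsilon\langle r\rangle}$ changes the coefficients of $\Delta$
by $O(\varepsilon)$. It multiplies the kernel of $N_0$ by a factor
equal to $1+O(\varepsilon(1+d)e^{\varepsilon d})$, with the same bound
for the derivatives of the error. By Lemma~\ref{L2}, the conjugated
operator tends to $\Delta N_0$ in norm as $\varepsilon\to0$. So it is
invertible for small $\varepsilon$.
\end{proof}

\subsubsection*{Manifold $G$}

\noindent$\bullet$\,\,\,Here we show that $\lambda$ determines the
limits of $H$ at the two ends of the geodesics.

For a distant point $y$, let $\theta_y(z)$ be the polar angle of $z$
about $y$, counted from $o$. Put $s_y:=J(o,y)\,\theta_y$. The gradient
of $s_y$ is orthogonal to $\nabla_zd(z,y)$ and has the length
$J(o,y)/J(z,y)$. By Lemma~\ref{L1}, $s_y$ converges in
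$C^\infty_{\rm loc}$ to a function $s_\eta$ as $y\to\eta$, and
$|\nabla s_\eta|=k(\cdot,\eta)$. The function $s_\eta$ is constant on
each geodesic $(\xi,\eta)$. So it is a coordinate on the leaf
$\{\eta={\rm const}\}\subset G$, and it increases when $\xi$ moves in
the positive direction.

On the circle of radius $R$ about $o$, the polar angles about $z$ and
$o$ are related by
$$
d\theta_z(y)=\langle\nabla_yd(z,y),\nabla_yd(o,y)\rangle\,
\frac{J(o,y)}{J(z,y)}\,d\theta_o(y).
$$
The scalar product tends to $1$ as $R\to\infty$, so
$\nu_z=k(z,\cdot)\,\nu_o$. The measure on $SM$ is therefore
$k\,dA\,d\nu_o=dt\,ds_\eta\,d\nu_o(\eta)$, that is,
\begin{equation}\label{disint}
d\lambda=ds_\eta\,d\nu_o(\eta).
\end{equation}
Let $H_+$ be the Hilbert transform along these leaves in the coordinate
$s=s_\eta$:
$$
H_+a(s,\eta):=\frac1\pi\ {\rm p.v.}\!\int\frac{a(s',\eta)}{s-s'}\,ds' .
$$
Define $H_-$ in the same way on the leaves $\{\xi={\rm const}\}$,
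oriented by the positive motion of $\eta$. By (\ref{disint}), $H_\pm$
are bounded in $L^2(G)$.

The conditional measures of $\lambda$ on almost all leaves are unique
up to a constant factor on each leaf. The Hilbert transform does not
change under an increasing affine substitution. Hence {\it the
operators $H_\pm$ depend only on $\lambda$ and the orientation of
$\Gamma$}.

\begin{Lemma}\label{L4}
For $a\in L^2(G)$, put $f_a:=\frac1{2\pi}(YT_0^*a-T_1^*a)$. Then
\begin{align}
&Ha^\sharp=(H_+a)^\sharp-I_+f_a=(H_-a)^\sharp+I_-f_a,\label{half}\\
&2\pi\,(H_+-H_-)\,a=T_1T_0^*a-T_0T_1^*a.\label{full}
\end{align}
\end{Lemma}

\begin{proof}
All the terms depend continuously on $a\in L^2(G)$, as distributions in
(\ref{half}) and in $L^2(G)$ in (\ref{full}). So let
$a\in C_c^\infty(G)$. Then $f_a$ is decaying, and $XHa^\sharp=f_a$ by
(\ref{PU}) and (\ref{adj}). Both formulas follow by integration along
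$\gamma$ once we show that
$$
Ha^\sharp(\gamma(t),\dot\gamma(t))\to H_\pm a(\gamma)
\quad\text{as }t\to\pm\infty .
$$
Let $t\to+\infty$ and $y=\gamma(t)\to\eta$; the other case is
symmetric. The kernel of $H$ is
$\frac1{2\pi}\cot\frac{\theta-\theta'}2$. The function
$a^\sharp(y,\cdot)$ is supported in two arcs of length $O(1/J(o,y))$
around $\pm\dot\gamma(t)$. The arc around $-\dot\gamma(t)$ contributes
$o(1)$. On the other arc, use the variable $s_y$. By Lemma~\ref{L1},
both $s_y$ and $\nabla_zd(z,y)$ converge in $C^\infty_{\rm loc}$. So
$a^\sharp(y,\cdot)$, as a function of $s_y$, converges in $C^1$ to
$a(\cdot,\eta)$, with uniformly bounded supports. In this variable the
kernel is $\frac1{\pi(s-s')}+o(1)$, and the claim follows.
\end{proof}

\subsubsection*{Algebra on $G$}

\noindent$\bullet$\,\,\,Introduce the space and the algebra of its
continuous multipliers
\begin{align*}
\mathscr H&:=\{a\in L^2(G)\ |\ H_+a=H_-a=-ia\},\\
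\mathfrak A&:=\{F\in C(G)\ |\ \sup|F|<\infty,\ \
F\mathscr H\subset\mathscr H\}.
\end{align*}
Both are defined in terms of the data alone. We now find out what they
mean on $M$.

\begin{Lemma}\label{L5}
A function $a\in L^2(G)$ belongs to $\mathscr H$ if and only if
$(a^\sharp)_n=0$ for all $n\le0$. Moreover, $\mathscr H\ne\{0\}$.
\end{Lemma}

\begin{proof}
The condition on the modes says that $Ha^\sharp=-ia^\sharp$. If it
holds, then $f_a=XHa^\sharp=0$, and (\ref{half}) gives $H_\pm a=-ia$.

Conversely, let $a\in\mathscr H$. By (\ref{full}), the odd function
$T_1T_0^*a$ equals the even function $T_0T_1^*a$. So both vanish. By
Proposition~\ref{P1}, $T_0^*a=T_1^*a=0$. Hence $f_a=0$, and
(\ref{half}) gives $Ha^\sharp=-ia^\sharp$.

To find a nonzero element, use the polar coordinates about $o$. Take
$\alpha:=d(\chi(r)\cos\theta)$, where $\chi=0$ near $0$ and $\chi=1$
for $r\ge1$. This form is decaying by Lemma~\ref{L1}, and
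$I\alpha=\cos\theta(\eta)-\cos\theta(\xi)$ is odd and nonzero. Suppose
that $I\alpha=T_1h$. Then $h\in W^\infty$ by (\ref{param}), and
$I(\alpha+{*dh})=0$. Lemma~\ref{L3} gives $\Delta h=0$. So $h=0$ and
$I\alpha=0$, which is false.

Thus the closed range of $T_1$ does not contain all odd functions.
Hence there is a real odd $b\ne0$ with $T_1^*b=0$. Also $T_0^*b=0$ by
parity, so $Hb^\sharp=(H_+b)^\sharp$ by (\ref{half}). The lift of
$b+iH_+b\ne0$ is then $b^\sharp+iHb^\sharp$, which has only positive
modes.
\end{proof}

\begin{prop}\label{P2}
A bounded continuous function $F$ on $G$ belongs to $\mathfrak A$ if
and only if, for every $x\in M$, the restriction of $F^\sharp$ to the
circle $S_xM$ extends holomorphically to the disc.
\end{prop}

\begin{proof}
The `if' part follows from Lemma~\ref{L5}.

Let $F\in\mathfrak A$, and fix a nonzero $a\in\mathscr H$. The lowest
nonzero mode of $a^\sharp$ is annihilated by $\eta_-$, so its zeros are
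isolated. All the products $F^na$ lie in $\mathscr H$. Hence, for
almost every $x$, their restrictions to $S_xM$ are the boundary values
of functions $a_n(\zeta)$ of the Hardy class $H^2$ in the unit disc,
with $a_0\not\equiv0$. The relation $a_na_0^{n-1}=a_1^n$ holds on the
circle, and so in the disc. Therefore
$$
|a_1(\zeta)/a_0(\zeta)|^n\,|a_0(\zeta)|=|a_n(\zeta)|
\le C(\zeta)\,(\sup|F|)^n
$$
wherever $a_0(\zeta)\ne0$. Letting $n\to\infty$, we get
$|a_1/a_0|\le\sup|F|$. So $a_1/a_0$ is a bounded holomorphic function
with the boundary values $F^\sharp$. Thus the negative modes of
$F^\sharp$ vanish for almost all $x$ and, by continuity, for all $x$.
\end{proof}

\noindent$\bullet$\,\,\,So each point $x\in M$ gives an analytic disc
in the spectrum of $\mathfrak A$. It is bounded by the curve
$\ell_x\subset G$ of the geodesics through $x$. It remains to recognize
these curves.

By a {\it pencil} we mean the graph
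$\ell=\{(\iota(\eta),\eta)\,|\,\eta\in\Gamma\}$ of a continuous
involution $\iota$ of $\Gamma$ without fixed points. Every $\ell_x$ is
a pencil. A pencil divides the annulus $G$ into two sides, which are
interchanged by the reversal of geodesics. The {\it degree} of a
continuous function $E:G\to\mathbb C\setminus\{0\}$ is its winding
number along any pencil, run in the positive direction of $\eta$.

We call a pencil $\ell$ {\it principal} if there is an element
\begin{equation}\label{factor}
F=p\,E\in\mathfrak A,
\end{equation}
where $E$ is continuous, nowhere zero and of degree one, and $p$ is a
real continuous function that vanishes exactly on $\ell$ and has
opposite signs on its two sides.

\begin{Lemma}\label{L6}
For every $x\in M$, the pencil $\ell_x$ is principal.\end{Lemma}

\begin{proof}
{\it The function $p$.} Let $r=d(x,\cdot)$, and let $\vartheta$ be the
angle from $\nabla r$ to the vector in $SM$. The function
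$r\sin\vartheta=\mp Y(r^2/2)$ is smooth. It vanishes exactly on the
geodesics through $x$, and its differential is nonzero there. Fix a
small $\delta>0$. Let $p(\gamma)$ be a smooth odd function of the
signed distance from $x$ to $\gamma$, which has a simple zero at $0$
and no other zeros, and equals $\pm1$ outside $[-\delta,\delta]$. With
the proper choice of sign,
$$
p^\sharp=q\,r\sin\vartheta,\qquad 0<q\in C^\infty(SM).
$$
The function $\log|p|$ is even, has compact support, and lies in
$L^2(G)$. Its fibre average is
$h_0=\log(r/2)+(\log q)_0$.

By the Gauss lemma, $J(x,\cdot)/r=1+r^2\cdot({\rm smooth})$ near $x$.
Hence $\Delta h_0=2\pi\delta_x+f$ with a smooth $f$. We claim that $f$
is decaying. Take a distant point $y_0$ and a short geodesic arc $z(n)$
orthogonal to $[x,y_0]$ at $z(0)=x$. For $y$ near $y_0$, the geodesics
through $y$ that lie in ${\rm supp}\log|p|$ cross this arc
transversally. The value of $p$ on the geodesic through $y$ and $z(n)$
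is $n\,\tilde q(y,n)$, and
$$
h_0(y)=\frac1\pi\int\log|n\,\tilde q(y,n)|\,
\frac{\cos\beta(y,n)}{J(y,z(n))}\,dn ,
$$
where $\beta$ is the angle of incidence. By Lemma~\ref{L1}, the
functions $\log|\tilde q|$, $\beta$ and $\log J$ have uniformly bounded
derivatives. The singularity at $n=0$ does not move with $y$. So all
the derivatives of $h_0$ are $O(1/J(x,\cdot))$, which proves the claim.

{\it The correction.} By Proposition~\ref{P1}, there is a real
$\varphi\in e^{-\varepsilon\langle r\rangle}W^3$ with
$\Delta N_0\varphi=-2\pi f$. By the Sobolev embedding,
$|\varphi|+|\nabla\varphi|\lesssim e^{-\varepsilon\langle r\rangle}$.
So $\sigma:=I\varphi$ is bounded. It is also locally H\"older, because
nearby geodesics separate at most exponentially. Put
$$
w:=\log|p|+\sigma\in L^2(G),\qquad h:=(w^\sharp)_0 .
$$
Then $\Delta h=2\pi\delta_x$. Hence $h=\log|\phi|$, where $\phi$ is
holomorphic on $M$ and has a simple zero at $x$ and no other zeros.

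{\it The element $F$.} Over $M\setminus\{x\}$, define
$$
F^\sharp:=\phi\,\exp\,(w^\sharp-h+iHw^\sharp).
$$
Write $\mu:=\log q+\sigma^\sharp$. This function is locally H\"older,
so $H\mu$ is continuous. We have
$w^\sharp=\log|1-e^{2i\vartheta}|+\log(r/2)+\mu$ and
$h=\log(r/2)+\mu_0$. Therefore
\begin{gather*}
F^\sharp=\phi\,(1-e^{2i\vartheta})\,e^{\mu-\mu_0+iH\mu}
=p^\sharp E^\sharp,\\
E^\sharp:=-2i\,\frac{\phi\,e^{i\vartheta}}{q\,r}\,
e^{\mu-\mu_0+iH\mu}.
\end{gather*}
The first expression shows that $F^\sharp$ is holomorphic in the
fibres. Let $z$ be a complex coordinate centred at $x$. Near $x$ one
has $\phi\sim{\rm const}\cdot z$ and $\vartheta=\theta-\arg z+o(1)$. So
$E^\sharp$ extends to a continuous nonvanishing function on the whole
of $SM$. It has the winding number one on each fibre.

Since $w$ is even, (\ref{PU}) gives
$XHw^\sharp=Yh=-X\arg\phi$ away from $x$. Also $|F^\sharp|=e^{w^\sharp}$.
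Hence $F^\sharp$ and $E^\sharp$ are constant along the geodesics that
miss $x$ and, by continuity, along all geodesics. So they are indeed
the lifts of functions $F$ and $E$ on $G$. Finally,
$|F|=|p|e^\sigma$ is bounded, and $F\in\mathfrak A$ by
Proposition~\ref{P2}.
\end{proof}

\begin{Lemma}\label{L7}
Every principal pencil equals $\ell_y$ for some $y\in M$.
\end{Lemma}

\begin{proof}
Let $\ell$ be principal, with $F=pE$ as in (\ref{factor}). Fix any
$y\in M$ and use $\zeta=e^{i\theta}$ as the coordinate on $S_yM$. Since
$E$ has degree one, $E^\sharp=|E^\sharp|\,\zeta e^{i\beta}$ there, with
a real continuous $\beta$. Put $O:=\exp(i\beta-H\beta)$. By Zygmund's
theorem \cite[Ch.~III]{Gar}, $O$ and $1/O$ belong to the Hardy class
$H^2$. By Proposition~\ref{P2}, the function
$$
P:=\frac{F^\sharp}{\zeta O}=p^\sharp\,|E^\sharp|\,e^{H\beta}
$$
has only modes $\ge-1$. It is also real on the circle. So it continues
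by reflection to the double of the disc, with at most simple poles at
$0$ and $\infty$. In other words, $P$ is a real trigonometric
polynomial of degree at most one. We conclude that
\begin{itemize}
\item[$(*)$] on each fibre, $p^\sharp$ has almost everywhere the same
sign as a trigonometric polynomial $P$ of degree at most one.
\end{itemize}
In particular, $p^\sharp$ cannot take the signs $+,-,+,-$ at four
cyclically ordered points of one fibre.

Take two geodesics of $\ell$ that are distinct as sets. Their ends
interlace on $\Gamma$, so they meet at a point $y\in M$. Then
$p^\sharp$ has four zeros on $S_yM$. We show that it vanishes on the
whole of this fibre.

Suppose it does not. Then $P\not\equiv0$, so $P$ has at most two zeros.
Hence one of the four zeros, say $v_0$, satisfies $P(v_0)\ne0$. We may
assume that $P(v_0)>0$. Choose $v_1,v_2\in S_yM$ close to $v_0$, on
opposite sides of it, at which $p^\sharp>0$. Then $p^\sharp(-v_1)<0$.
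The geodesic of $v_0$ lies in $\ell$, so arbitrarily close to $(y,v_0)$
there are vectors $(y',v_0')$ at which $p^\sharp<0$. On $S_{y'}M$, the
function $p^\sharp$ then has the signs $+,-,+,-$ at points close to
$v_1,v_0,v_2,-v_1$. This contradicts $(*)$.

Thus $\ell_y\subset\ell$. Both are graphs over $\Gamma$, so they
coincide.
\end{proof}

\subsubsection*{Determination of $\{M,g\}$}

\noindent$\bullet$\,\,\,Suppose that we are given only the circle
$\Gamma$ and the measure $\lambda$ of an unknown Anosov plane. A copy
of the plane is constructed as follows.
\smallskip

{\it Step 1.}\,\,\,Choose an orientation of $\Gamma$, and thereby of
$M$. Disintegrate $\lambda$ along the two foliations of $G$ and form
the operators $H_\pm$.
\smallskip

{\it Step 2.}\,\,\,Find the space $\mathscr H$ and the algebra
$\mathfrak A$.
\smallskip

{\it Step 3.}\,\,\,Let $M'$ be the set of principal pencils. By
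Lemmas~\ref{L6} and~\ref{L7}, the map $x\mapsto\ell_x$ is a bijection
of $M$ onto $M'$.
\smallskip

{\it Step 4.}\,\,\,For $\ell\in M'$ with the involution $\iota$, let
$G_\ell$ be the set of $(\xi,\eta)$ such that $\eta,\xi,\iota(\eta)$
are positively ordered. Put
$$
d'(\ell,\ell'):=\tfrac14\,\lambda(G_\ell\,\triangle\,G_{\ell'}).
$$
Up to a null set, $G_{\ell_x}\triangle\,G_{\ell_y}$ consists of the
geodesics that separate $x$ from $y$. By Crofton's formula,
$d'(\ell_x,\ell_y)=d(x,y)$.

\begin{proof}[Proof of the Theorem]
Identify $\Gamma_1$ with $\Gamma_2$ by $\Phi$. The procedure then
yields the same space $(M',d')$ for both planes. So the relation
$\ell_{\Psi(x)}=\ell_x$ defines a distance preserving bijection
$\Psi:M_1\to M_2$. It is a Riemannian isometry by the Myers--Steenrod
theorem. A point $x$ lies on the geodesic $(\xi,\eta)$ if and only if
$(\xi,\eta)\in\ell_x$. Hence $\Psi$ takes each geodesic to the geodesic
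with the same pair of ends, and its boundary map is $\Phi$.
\end{proof}

\noindent$\bullet$\,\,\,It remains to derive the corollaries. In both,
the two metrics are bi-Lipschitz equivalent. So their lifts to the
universal cover have the same circle $\Gamma$, with the same action of
$\pi_1(S)$. It suffices to check that $\lambda_1=\lambda_2$. Indeed,
the isometry given by the Theorem is then the identity on $\Gamma$.
Therefore it commutes with $\pi_1(S)$ and descends to $S$.

\begin{proof}[Proof of Corollary \ref{C1}]
First we check that the universal cover of an admissible surface is an
Anosov plane. Condition (A1) holds for every asymptotically hyperbolic
metric, and $K\to-1$ at infinity. For (A2) we repeat Eberlein's
argument \cite{Eb}. The functions $K\circ\gamma$, together with the
constant $-1$, form a shift-invariant family that is compact under
locally uniform convergence. The corresponding Jacobi equations have no
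conjugate points and no nonzero bounded solutions. By Green's lemma,
their nonzero solutions that vanish at a point are unbounded on each
side of it.

It follows that the solutions with $j_T(-T)=0$, $j_T(0)=1$ are
uniformly bounded on $[-T,0]$. Otherwise we could normalize them at
their maximum points and pass to a limit. This limit would be a nonzero
solution, bounded on an interval and vanishing at each finite end of
it, and all such solutions were just excluded. So the Green solution
$j^+=\lim j_T$ satisfies $j^+(s)\lesssim j^+(t)$ for $s\le t$. There is
also a $T_0$ such that always $j^+(t+T_0)\ge2j^+(t)$. Otherwise $j^+$
would be comparable to a constant on arbitrarily long intervals, and a
limit would be a nonzero bounded solution. This gives (A2).

Both metrics are bi-Lipschitz to a hyperbolic metric with funnel ends.
Hence the boundary of the universal cover of $\overline S$ is an open
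dense subset of $\Gamma$. Take $\xi_1,\dots,\xi_4$ in this subset.
Geodesics with a common end approach each other there, and along them
$|\frac d{dt}\log\rho|\to1$ \cite{GGSU}. So they cross
$\{\rho=\varepsilon\}$ at points whose distance tends to zero.
Therefore (\ref{cross}) becomes
$$
\lambda([\xi_1,\xi_2]\times[\xi_3,\xi_4])
=d^R(\xi_1,\xi_3)+d^R(\xi_2,\xi_4)-d^R(\xi_1,\xi_4)-d^R(\xi_2,\xi_3).
$$
Such rectangles determine the measure, so $\lambda_1=\lambda_2$.

The resulting isometry $\psi$ of $S$ extends continuously to
$\partial\overline S$ as the identity. It is conformal for the smooth
metrics $\rho^2g_1$ and $\rho^2g_2$, so it is smooth up to the
boundary.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C2}]
Let $a\in\pi_1(S)$ be hyperbolic, with the fixed points
$a^\pm\in\Gamma$. It translates the geodesic $(a^-,a^+)$ by the minimal
length $L(a)$ of its free homotopy class, and
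$$
L(a)=\lim_{n\to\infty}\big[\,d(a^{-1}o,a^no)-d(o,a^no)\,\big]
=d(o,ao)-2(a^{-1}o\,|\,a^+).
$$
Let $a,b$ be hyperbolic with no common fixed points. We use the
continuity of the Gromov product and the identity
$d(o,a^nb^no)=d(o,a^no)+d(o,b^no)-2(a^{-n}o\,|\,b^no)$. They give the
familiar limit
\begin{multline*}
L(a^nb^n)-L(a^n)-L(b^n)\\
\longrightarrow 2\big[(a^-|a^+)+(b^-|b^+)-(a^-|b^+)-(b^-|a^+)\big].
\end{multline*}
Since the limit set is $\Gamma$, the pairs $(a^-,a^+)$ are dense in
$G$. By continuity, the right-hand side of (\ref{cross}) is the same
for both metrics, and $\lambda_1=\lambda_2$.
\end{proof}

We close with a remark on the scope of the result. The hypotheses (A1)
and (A2) are imposed on both surfaces. They are needed for the uniform
estimates and for the limits $H_\pm$, and we make no claim about
surfaces that are merely free of conjugate points. On the other hand,
Lemma~\ref{L7} works at one point of $M$ at a time. This is why the
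proof needs neither a group action nor a finite area.

\end{document}
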